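\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ril}{\mathcal{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[The boundary of the Riley slice]
{Parabolic generating pairs of 2-bridge link groups and the dimension of the boundary of the Riley slice}
\author{Claude}
\date{Autonomous unpublished manuscript}

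\subjclass[2020]{Primary 30F40, 57K32; Secondary 28A78}

\begin{abstract}
We show that the boundary of the Riley slice has Hausdorff dimension strictly between $1$ and $2$, and that the Riley slice is a John domain. As an application, almost every Kleinian group generated by two parabolic transformations is geometrically finite. The proofs rest on uniform estimates for the parabolic generating pairs of hyperbolic $2$-bridge link groups.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

In \cite{Adams}, Adams identified the hyperbolic $2$-bridge link groups as the only torsion-free Kleinian groups of finite covolume which are generated by two parabolic transformations. Every non-elementary group with two parabolic generators is conjugate to
\[
G_\omega=\langle A,B_\omega\rangle,\qquad
A=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad
B_\omega=\begin{pmatrix}1&0\\ \omega&1\end{pmatrix},
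\]
for some $\omega\in\CC-\{0\}$. The underlying problem, which goes back to Riley, is to describe the set of all $\omega$ for which $G_\omega$ is discrete.

The non-free discrete groups form a countable set. Agol \cite{Agol} announced a classification of these groups and of their parabolic generating pairs. Lee and Sakuma \cite{LS3} classified the pairs for genus-one $2$-bridge knots, and complete proofs were given in \cite{ALSS,AOPSY}.

The remaining discrete groups are free. They fill the closure of the {\it Riley slice} $\Ril$, the set of $\omega$ such that $G_\omega$ is discrete and free and the quotient of its domain of discontinuity is a four-times punctured sphere \cite{KS,KoS}. Ohshika and Miyachi \cite{OM}, following Minsky's work on punctured torus groups \cite{Minsky}, proved that $\partial\Ril$ is a Jordan curve. All but countably many of its points represent geometrically infinite groups. In computer pictures the curve looks like a fractal (see \cite{ASWY,EMS}). For the analogous slices of punctured torus groups, Miyachi \cite{Miyachi} proved that the boundary has inward cusps at the rational points. These results do not determine the size of $\partial\Ril$, and we know of no earlier proof that it has zero area.

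Our main result is the following.

\begin{theorem}
\label{thm:dimension}
The Hausdorff dimension of the boundary of the Riley slice satisfies
\[
1<\dim_H\partial\Ril<2 .
\]
Moreover, there is $\eps>0$ such that every subarc of $\partial\Ril$ has Hausdorff dimension at least $1+\eps$.
\end{theorem}

If $G_\omega$ is not free, then $\omega$ is algebraic. So the upper bound settles the discreteness problem up to a null set.

\begin{corollary}
For Lebesgue almost every $\omega\in\CC$, the group $G_\omega$ is discrete if and only if $\omega\in\Ril$. In particular, the parameters of the geometrically infinite two-parabolic Kleinian groups form a set of area zero.
\end{corollary}

Under the dictionary between Kleinian groups and rational maps, the complement of $\Ril$ is an analogue of the Mandelbrot set. The boundary of the Mandelbrot set has Hausdorff dimension $2$ by a theorem of Shishikura \cite{Shishikura}, so the two sides differ at this point.

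We also determine the regularity of the slice itself. A domain in the Riemann sphere is a {\it John domain} if it has a base point and a constant $c>0$ with the following property: each point $x$ is joined to the base point by a path on which every point $x'$ is at distance at least $c\,d(x,x')$ from the boundary. This condition allows inward cusps, but it rules out outward cusps and bottlenecks, uniformly at all scales.

\begin{theorem}
\label{thm:john}
The domain $\Ril\cup\{\infty\}$ is a John domain.
\end{theorem}

Both theorems are obtained by approximating $\partial\Ril$ by $2$-bridge link groups. Let $\Psi:\{|\zeta|>1\}\to\Ril$ be the conformal map which fixes $\infty$ and has positive derivative there. It extends to a homeomorphism of the closures, and we put
\[
f(\nu)=\Psi(e^{\pi i\nu})\qquad(\nu\in\RR).
\]
Call $r=q/p\in(0,1)$ a {\it hyperbolic slope} if the $2$-bridge link $K(r)$ is hyperbolic, that is, if $q\ne1,p-1$. The holonomy of $K(r)$ takes the upper meridian pair to $(A,B_{\omega_r})$ for some $\omega_r$ in the upper half-plane.

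\begin{theorem}
\label{thm:holder}
There are $C,\alpha>0$ such that
\[
|f(\nu)-f(\nu')|\le C|\nu-\nu'|^\alpha
\qquad\text{and}\qquad
|\omega_r-f(r)|\le Cp^{-\alpha}
\]
for all $\nu,\nu'\in\RR$ and all hyperbolic slopes $r=q/p$.
\end{theorem}

The strategy is as follows. By a theorem of Gu\'eritaud and Futer \cite{GF}, all tetrahedra of the Sakuma--Weeks triangulation \cite{SW} of $S^3-K(r)$ are positively oriented. Suppose that two slopes have a common initial part in their continued fractions. Then the differences of the logarithms of their shape parameters satisfy a linear three-term recursion, and positivity yields a quantity which increases along it. We show that this quantity grows exponentially with the number of partial quotients, and that a partial quotient $n$ contracts distances by a factor comparable to $n^{-3}$. Comparing three links, we show that the distortion of the contraction is bounded. It follows that $\partial\Ril$ is assembled from a compact family of arcs, none of which is rectifiable.

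Several of the ideas have earlier sources. The monotone quantity is a finite-difference form of the positivity which underlies the rigidity of positively oriented triangulations (see Neumann--Zagier \cite{NZ} and Choi \cite{Choi}). Exponential contraction is a form of McMullen's inflexibility \cite{McMullen}; our estimates require no lower bound on the injectivity radius. The principle that a nowhere flat curve has dimension greater than $1$ is due to Bishop and Jones \cite{BJ}. Their theorem assumes non-flatness at every scale, which we do not have near cusps, so we argue directly. Some of our constants come from compactness arguments, and we obtain no numerical estimate of the dimension.

\section{Markoff maps associated with 2-bridge links}
\label{sec:markoff}

The group of the trivial tangle of slope $\infty$ is freely generated by two meridians $a,b$. Let $\alpha_s$ be the simple loop of slope $s\in\QQ\cup\{\infty\}$ on its Conway sphere. We orient the meridians so that $\alpha_0=ab^{-1}$ and $\alpha_1=ab$. Let $\rho_\omega$ be the representation $a\mapsto A$, $b\mapsto B_\omega$.

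A {\it Markoff map} is a function $\phi:\QQ\cup\{\infty\}\to\CC$ such that
\begin{equation}
\label{eq:markoff}
\begin{gathered}
\phi(s)^2+\phi(s')^2+\phi(u)^2=\phi(s)\phi(s')\phi(u),\\
\phi(u)+\phi(u')=\phi(s)\phi(s')
\end{gathered}
\end{equation}
whenever $(s,s',u)$ and $(s,s',u')$ are adjacent Farey triangles. We write $t=\phi^2$. Then
\begin{equation}
\label{eq:squares}
\begin{gathered}
t(u)t(u')=(t(s)+t(s'))^2,\\
t(u)+t(u')=t(s)t(s')-2t(s)-2t(s'),\\
t(s)t(s')t(u)=(t(s)+t(s')+t(u))^2 .
\end{gathered}
\end{equation}
By the last identity, three non-zero values of $t$ on a Farey triangle are Laurent polynomials, with integer coefficients, in their ratios.

To $\omega$ we attach the Markoff map with $(\phi(\infty),\phi(0),\phi(1))=(0,\sqrt\omega,i\sqrt\omega)$. Then
\[
\tr\rho_\omega(\alpha_s)=2-t(s),
\]
and $t(s)=0$ if and only if $\rho_\omega(\alpha_s)$ is the identity transformation (see \cite{ASWY,LS2}).

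We use the following description of the Riley slice.

\begin{theorem}[\cite{KMS,KS,KoS,OM}]
\label{thm:riley}
The closure $\overline\Ril$ is the set of $\omega$ for which $\rho_\omega$ is discrete and faithful, and $\partial\Ril$ is a Jordan curve. For a rational number $u\in[0,1]$, the point $f(u)$ is the only $\omega\in\overline\Ril$ with $\im\omega\ge0$ for which $\rho_\omega(\alpha_u)$ is parabolic.
\end{theorem}

Here $\Psi$ is the Ahlfors--Bers parametrization of $\Ril$ by the Teichm\"uller space of the Conway sphere modulo the Dehn twist along $\alpha_\infty$, and $f(u)$ is the maximal cusp obtained by pinching $\alpha_u$. Note that $f(-\nu)=\overline{f(\nu)}$.

\begin{definition}
{\rm A {\it Farey interval} is a closed bounded interval whose endpoints are Farey neighbors. Its mediant divides it into two Farey intervals. The {\it chain} of a hyperbolic slope $r$ is the sequence
\[
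[0,1]=I_0\supset I_1\supset\dots\supset I_N
\]
of all Farey intervals containing $r$ in their interiors. Thus $r$ is the mediant of $I_N$.

Put $\eps_j=1$ if $I_j$ and $I_{j+1}$ have the same right endpoint, and $\eps_j=-1$ otherwise. An index $j$ with $\eps_{j-1}\ne\eps_j$ is a {\it hinge}. List $0$, the hinges and $N$ in increasing order as $h_0,h_1,\dots$, and put $n_i=h_{i+1}-h_i$. The intervals $I_j$ with $h_i\le j\le h_{i+1}$ form a {\it fan} of {\it length} $n_i$. Their common endpoint is its {\it pivot}.

A Farey interval $J\subset[0,1]$ likewise has a chain $I_0\supset\dots\supset I_m=J$, with hinges defined in the same way.}
\end{definition}

For the Markoff map attached to $\omega_r$, and for $I_j=[s,s']$, put
\[
y_j=t(s)/t(s').
\]
We have $y_0=-1$, and $y_1$ is $\omega_r$ or $-1/\omega_r$. Since $t(r)=0$, we also have $y_N=-1$.

\begin{theorem}
\label{thm:links}
For every hyperbolic slope $r$, the following hold.
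\begin{enumerate}
\item[\rm(1)] $\im y_j>0$ for $1\le j\le N-1$.
\item[\rm(2)] $t(s)\ne0$ for every rational $s\in[0,1]$ outside the interior of $I_N$.
\item[\rm(3)] Each $I_j$ has an endpoint $s$ with $|t(s)|\le4$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The Sakuma--Weeks triangulation has two tetrahedra for each $j$ with $1\le j\le N-1$, and their shape parameter is $-1/y_j$. (See \cite{ASWY,LS2} for the description of this triangulation by the Markoff map.) They are all positively oriented by \cite[Appendix]{GF}.

(2) By \cite[Main Theorem~2.3]{LS1}, $\alpha_s$ is null-homotopic in $S^3-K(r)$ only if $s$ is equivalent to $\infty$ or $r$ under the group generated by the reflections in the Farey edges ending at $\infty$ or $r$. The slopes in question lie in the standard fundamental domain of that group and differ from $\infty$ and $r$.

(3) By \cite[Theorem~1]{Bowditch}, the vertices with $|\phi|\le2$ span a connected subgraph of the Farey graph. It contains $\infty$ and $r$, which are separated by the endpoints of $I_j$.
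\end{proof}

For example, $\omega_{2/5}=e^{\pi i/3}$ gives $y_1=e^{2\pi i/3}$, and $\omega_{3/8}=1+i$ gives $y_1=y_2=(-1+i)/2$.

Finally, we recall a special case of the theorem of J\o rgensen and Klein \cite{JK}. Suppose that the groups $G_{\omega_n}$ are discrete and $\omega_n\to\omega\ne0$. Then $G_\omega$ is discrete, and for large $n$ the assignment $A\mapsto A$, $B_\omega\mapsto B_{\omega_n}$ extends to a homomorphism.

\begin{convention}
{\rm The symbols $\lesssim$, $\asymp$ and $O(\cdot)$ refer to constants which do not depend on the slopes, intervals or indices under consideration. The word ``bounded'' is used in the same sense.}
\end{convention}

\section{Traces near hinges and along fans}
\label{sec:traces}

Let $\TT$ be the closure of the set of $\omega\ne0$ for which $G_\omega$ is discrete and torsion-free.

\begin{lemma}
\label{lem:bounds}
The set $\TT$ is disjoint from the open unit disk and from the interval $(-4,4)$. For a hyperbolic slope $r$, the following hold.
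\begin{enumerate}
\item[\rm(1)] $t(s)\in\TT$ for every $s$ as in Theorem~{\rm\ref{thm:links}(2)}.
\item[\rm(2)] $|\omega_r|\le4$, and $|\phi|\le6$ at both endpoints of each $I_{h_i}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The assertion about the disk is Shimizu's lemma. If $\omega\in(-4,4)$ is non-zero, then one of $AB_\omega^{\pm1}$ is elliptic. If also $\omega\in\TT$, then by \cite{JK} this element has finite order, and so do its non-trivial images in the approximating groups. This is a contradiction.

(1) The loop $\alpha_s$ is a product of two meridians. Since $t(s)\ne0$, they generate a subgroup of the link group which is conjugate to $G_{t(s)}$.

(2) As $|t(0)|=|t(1)|=|\omega_r|$ and $y_N=-1$, Theorem~\ref{thm:links}(3) gives the assertions for $\omega_r$, $I_0$ and $I_N$. Let $h$ be a hinge, and suppose that $|\phi(s)|>2$ at an endpoint $s$ of $I_h$. One of $I_{h\pm1}$ also has $s$ as an endpoint. The other endpoints of these two intervals have $|\phi|\le2$, and they form a Farey triangle with $s$. Hence $|\phi(s)|^2\le4|\phi(s)|+8$.
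\end{proof}

Put $z_j=\log y_j$, with $0<\im z_j\le\pi$, and
\[
g(z)=2\log\bigl(2\cosh(z/2)\bigr),
\]
with the principal branch of the logarithm. The derivative $g'(z)=\tanh(z/2)$ maps the strip $0<\im z<\pi$ into the upper half-plane.

Suppose that $1\le j\le N-1$ and that $j$ is at bounded distance from some $h_i$. By Lemma~\ref{lem:bounds} and \eqref{eq:squares}, $y_j$ is bounded away from $0$, $-1$ and $\infty$. Thus $z_j$ lies in a fixed compact set, near which $g$ is holomorphic.

\begin{lemma}
\label{lem:recursion}
For $1\le j\le N-1$, we have
\begin{equation}
\label{eq:recursion}
\eps_j\bigl(z_{j+1}-\tfrac12z_j\bigr)+\eps_{j-1}\bigl(z_{j-1}-\tfrac12z_j\bigr)=g(z_j).
\end{equation}
\end{lemma}

\begin{proof}
The first identity in \eqref{eq:squares} gives
\begin{equation}
\label{eq:y}
\begin{cases}
y_{j+1}y_{j-1}=(1+y_j^{\eps_j})^{2\eps_j}&\text{if $j$ is not a hinge;}\\
(y_{j+1}/y_{j-1})^{\eps_j}=(1+y_j)^2/y_j&\text{if $j$ is a hinge.}
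\end{cases}
\end{equation}
So \eqref{eq:recursion} holds modulo $2\pi i$. Note that $|\im g(z_j)|<\im z_j<\pi$. At a hinge, both sides of \eqref{eq:recursion} have imaginary part in $(-\pi,\pi)$. Otherwise the equation reads $z_{j+1}+z_{j-1}=z_j+\eps_jg(z_j)$, and the imaginary parts lie in $(0,2\pi]$ and $(0,2\pi)$ respectively. In both cases the two sides are equal.
\end{proof}

A tetrahedron at a hinge can be nearly flat. The next lemma provides two adjacent ones nearby which are not.

\begin{lemma}
\label{lem:fat}
There are $N_0\ge7$ and $c>0$ such that, for every hyperbolic slope and every hinge $h\le N-N_0$, some $j\in\{h,\dots,h+4\}$ satisfies $\im y_j\ge c$ and $\im y_{j+1}\ge c$.
\end{lemma}

\begin{proof}
Suppose not. Take a sequence of counterexamples with $N-h\to\infty$ and $c\to0$, and move $I_h$ to a fixed position by elements of $\mathrm{PSL}(2,\ZZ)$. By Lemma~\ref{lem:bounds}, we may assume that the Markoff maps converge and that $\eps_{h-1},\dots,\eps_{h+5}$ are constant. We keep the symbols $\phi$, $t$ and $y_j$ for the limits. Then $\im y_j\ge0$, and of any two consecutive terms of $y_h,\dots,y_{h+5}$ at least one is real.

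\medskip
\noindent{\bf Claim.} {\it No two consecutive terms of $y_{h-1},\dots,y_{h+6}$ are real.}

\begin{proof}[Proof of Claim]
Otherwise $t$ is real on a Farey triangle, and hence everywhere, by \eqref{eq:squares}.

\medskip
\noindent{\bf Case 1:} $h$ is bounded along a subsequence.
We may assume that $I_{h+1}$ is constant, and return to the original position. The limit of $\omega_r$ is real, so it is $\pm4$ by Lemma~\ref{lem:bounds}. Thus $|\phi(0)|=|\phi(1)|=2$. By induction using \eqref{eq:markoff}, $|\phi|$ is greater at the mediant of any Farey interval in $[0,1]$ than at its endpoints. Hence $|t|>4$ on $(0,1)\cap\QQ$. Since $h$ is a hinge, both endpoints of $I_{h+1}$ lie in $(0,1)$. This contradicts Theorem~\ref{thm:links}(3).

\medskip
\noindent{\bf Case 2:} $h\to\infty$.
Lemma~\ref{lem:bounds}(1) eventually applies to each fixed vertex. So $|t|\ge4$ everywhere. By \eqref{eq:squares}, either $t$ is everywhere positive, or each Farey triangle carries values $(X,-Y,-Z)$ with $X,Y,Z\ge4$ and $(X-Y-Z)^2=XYZ$.

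In the first case $\phi$ is real and nowhere zero. Then \eqref{eq:markoff} forces $|\phi|>2$ everywhere, contrary to Theorem~\ref{thm:links}(3).

In the second case, replace a vertex of largest modulus by the opposite vertex. If $X$ is largest, then $X>Y+Z$, because otherwise $(X-Y-Z)^2\le\min(Y,Z)^2<XYZ$. So $X-Y-Z=\sqrt{XYZ}\ge8$, and the new modulus is $(Y+Z)^2/X\le X-8$. If $Z$, say, is largest, the new modulus is $(X-Y)^2/Z\le|X-Y|\le Z-4$. Thus $X+Y+Z$ can be decreased by at least $4$ indefinitely, which is absurd.
\end{proof}

By the Claim, real and non-real terms alternate in $y_h,\dots,y_{h+5}$. So three of them, $y_{j-2},y_j,y_{j+2}$, are real and have non-real neighbors. Two points of the open upper half-plane cannot have a positive product or a negative quotient. Hence, by \eqref{eq:y}, these three terms are positive and their indices are hinges.

Now apply \eqref{eq:y} at $j\pm1$. The left-hand side is positive and $y_{j\pm1}$ is not real. This is possible only if $j\pm1$ is a hinge and $|y_{j\pm1}|=1$. But \eqref{eq:y} at $j$ gives $|y_{j+1}/y_{j-1}|^{\eps_j}\ge4$, a contradiction.
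\end{proof}

Consider a fan $I_h,\dots,I_{h+n}$ with pivot $s$, and let $u_k$ be the other endpoint of $I_{h+k}$. Put
\[
x=t(u_1)-t(u_0),\qquad x'=t(u_{n-1})-t(u_n).
\]
These numbers are bounded, by Lemma~\ref{lem:bounds}(2) and \eqref{eq:markoff}. For bounded $x$ and small $\theta$, the function
\[
F(\theta,x)=-\frac12-\frac1{2\theta}\arcsin\frac{x\sin\theta}{4\cos^2\theta}
\]
is holomorphic and even in $\theta$, and $F(0,x)=-\frac12-\frac x8$.

\begin{lemma}
\label{lem:fan}
If $n$ is sufficiently large, then after a change of signs of $\phi$ we have
\[
\phi(s)=2\cos\theta,\qquad \phi(u_k)=2i\cot\theta\,\sin\bigl((k+\sigma)\theta\bigr),
\]
where $\sigma=F(\theta,x)$ and $\sigma'=F(\theta,x')$ are bounded and
\[
\theta=\frac{\pi}{n+\sigma+\sigma'} .
\]
In particular, $t(s)=4-4\pi^2n^{-2}+O(n^{-3})$.
\end{lemma}

\begin{proof}
We have $\phi(u_{k+1})+\phi(u_{k-1})=\phi(s)\phi(u_k)$. If $\phi(s)=\pm2$, then the $\phi(u_k)$ form, up to signs, an arithmetic progression with difference $\pm2i$. So $n$ is bounded in that case. Otherwise write $\phi(s)=2\cos\theta$. Solving the recursion and using \eqref{eq:markoff}, we obtain
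\[
\phi(u_k)=2i\cot\theta\,\sin(\psi+k\theta)
\]
for some $\psi\in\CC$. Since $1\le|\phi(s)|\le6$, the number $|\cot\theta|$ is bounded below. As $\phi(u_0)$ and $\phi(u_n)$ are bounded, so are $\im\psi$ and $\im(\psi+n\theta)$. Thus $t(s)$ is within $O(1/n)$ of $[0,4]$. Since $t(s)\in\TT$, it tends to $4$ uniformly as $n\to\infty$.

After a change of signs, we may therefore assume that $\theta\to0$, $\re\theta\ge0$, and
\[
\psi=\sigma\theta,\qquad \psi+n\theta=m\pi-\sigma'\theta,
\]
with $\sigma,\sigma'$ bounded and $m\in\ZZ$. Then $\theta=m\pi/(n+\sigma+\sigma')$ and $m\ge1$.

Suppose that $m\ge2$ for a sequence of fans with $n\to\infty$. The number $k_0=\pi/\theta-\sigma$ has bounded imaginary part, and both $\re k_0$ and $n-\re k_0$ tend to infinity. We may assume that $\lfloor\re k_0\rfloor-k_0\to\xi$. For fixed $l\in\ZZ$ and $k=\lfloor\re k_0\rfloor+l$, we then have $t(u_k)\to-4(l+\xi)^2$. By Theorem~\ref{thm:links}(1), $\im(l+\xi)^2$ does not change sign as $l$ varies. So $\xi$ is real, and $-4(l+\xi)^2\in[-1,0]$ for some $l$. This contradicts Lemma~\ref{lem:bounds}. Hence $m=1$.

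Finally, $x=-4\cos^2\theta\,\sin((1+2\sigma)\theta)/\sin\theta$, which gives $\sigma=F(\theta,x)$. The same computation applies at the other end of the fan.
\end{proof}

We record two consequences, for large $n$ and for $x,x'$ in any fixed disk. First,
\begin{equation}
\label{eq:Y}
y_{h+k}^{\,\eps_h}=-\frac{\sin^2((k+\sigma)\theta)}{\sin^2\theta}.
\end{equation}
For fixed $k$, this is a holomorphic function $Y_k(t(s),x)$, defined for $t(s)$ near $4$, with $Y_k(4,x)=-(k-\frac12-\frac x8)^2$. Likewise $y_{h+n-k}^{\,\eps_h}=Y_k(t(s),x')$.

Second, the equation $\theta=\pi/(n+F(\theta,x)+F(\theta,x'))$ has a unique small solution $\theta$, which depends holomorphically on $(x,x')$. So $t(s)=T_n(x,x')$ for a holomorphic function $T_n$, and
\begin{equation}
\label{eq:T}
n^3\bigl(T_n(x,x')-T_n(0,0)\bigr)\longrightarrow-\pi^2(x+x')\qquad(n\to\infty)
\end{equation}
locally uniformly, together with all derivatives.

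\section{Comparison of two links}
\label{sec:two}

Let $r,\tilde r$ be hyperbolic slopes. For a quantity $X$ attached to both, write $\Delta X=X(r)-X(\tilde r)$, and put $v_j=\Delta z_j$. If $j\ge1$ and $I_{j+1}$ belongs to both chains, Lemma~\ref{lem:recursion} gives
\begin{equation}
\label{eq:linear}
\eps_j\bigl(v_{j+1}-\tfrac12v_j\bigr)+\eps_{j-1}\bigl(v_{j-1}-\tfrac12v_j\bigr)=\kappa_jv_j,
\end{equation}
where $\kappa_j$ is the average of $g'$ over the segment from $z_j(\tilde r)$ to $z_j(r)$. Thus $\im\kappa_j>0$. Put $E_j=\eps_j\im(v_{j+1}\bar v_j)$. Multiplying \eqref{eq:linear} by $\bar v_j$ and taking imaginary parts, we obtain the key identity
\begin{equation}
\label{eq:monotone}
E_j-E_{j-1}=(\im\kappa_j)\,|v_j|^2 .
\end{equation}
Since $v_0=0$, the sequence $E_j$ is non-decreasing and $0\le E_j\le|v_j||v_{j+1}|$.

\begin{definition}
{\rm Fix $N_0$ as in Lemma~\ref{lem:fat}. A Farey interval $J=I_m\subset[0,1]$ is a {\it block} if $m-N_0$ is $0$ or a hinge of its chain. The block has {\it order} $k$ if $m-N_0=h_k$. For hyperbolic slopes $r,\tilde r$ in the interior of such a block, put
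\[
D_0=|\omega_r-\omega_{\tilde r}|,\qquad D_i=\sqrt{E_{h_i+5}}\quad(1\le i\le k).
\]
Consider the intervals $I_j$ common to the chains with $j$ at bounded distance from $h_i$. A {\it local quantity at $h_i$} is one of the corresponding $z_j$, a value of $t$ at one of their endpoints, or a difference of two such values.}
\end{definition}

\begin{proposition}
\label{prop:two}
There are $\lambda<1$ and $n_*$ such that, for $r,\tilde r$ as above and $0\le i\le k$, the following hold.
\begin{enumerate}
\item[\rm(1)] $|\Delta X|\lesssim D_i\lesssim1$ for every local quantity $X$ at $h_i$. If $i\ge1$, then $|v_{h_i+5}|\asymp D_i$.
\item[\rm(2)] If the fans starting at $h_i$ in the two chains both have length at least $n_*$, then $D_i\asymp|\Delta t(s)|$, where $s$ is their pivot.
\item[\rm(3)] If $i<k$, then $D_i\asymp n_i^{-3}D_{i+1}$. If moreover $n_i\ge n_*$, then $|\Delta x'|\asymp D_{i+1}$ for the fan starting at $h_i$.
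\item[\rm(4)] $D_i\lesssim\lambda^{k-i}D_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $h=h_i$.

(1) For $j$ at bounded distance from $h$, the numbers $v_j$ and $\kappa_j$ are bounded. By \eqref{eq:linear}, the sums $|v_j|+|v_{j+1}|$ are all comparable to $V=|v_h|+|v_{h+1}|$. The values of $t$ are Laurent polynomials in two consecutive $y_j$, so $|\Delta X|\lesssim V$.

If $i=0$, then $V=|v_1|\asymp D_0$. If $i\ge1$, take $j$ as in Lemma~\ref{lem:fat} for the slope $r$. Then $\im\kappa_j$ and $\im\kappa_{j+1}$ are bounded below, so \eqref{eq:monotone} gives
\begin{equation}
\label{eq:gain}
E_{h+5}-E_{h-1}\gtrsim V^2\gtrsim E_{h+5}.
\end{equation}
Hence $V\asymp D_i$. The last assertion follows from $D_i^2\le|v_{h+5}||v_{h+6}|$.

(2) This is trivial for $i=0$, where $t(s)=\pm\omega$. Let $i\ge1$. By (1), $|\Delta t(s)|\lesssim D_i$ and $|\Delta x|\lesssim D_i$. Fix a large integer $K$. At $t(s)=4$, the derivatives of $\log Y_K$ and $\log Y_{K+1}$ with respect to $x$ are $O(1/K)$. So if $n_*$ is large in terms of $K$, then \eqref{eq:Y} gives
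\[
|v_{h+K}|,\ |v_{h+K+1}|\le\frac CK D_i+C_K|\Delta t(s)|,
\]
with $C$ independent of $K$. On the other hand, $D_i^2\le E_{h+K}\le|v_{h+K}||v_{h+K+1}|$. Taking $K\ge2C$, we obtain $D_i\lesssim|\Delta t(s)|$.

(3) For bounded $n_i$, this follows from the proof of (1). For large $n=n_i$, \eqref{eq:T} gives
\begin{equation}
\label{eq:across}
n^3\Delta t(s)=c\,\Delta x+c'\Delta x',
\end{equation}
where $c,c'$ are averages of the partial derivatives of $n^3T_n$ and are close to $-\pi^2$. By (1) and (2), $|\Delta x|\lesssim|\Delta t(s)|$. After enlarging $n_*$, we get $|\Delta x'|\asymp n^3|\Delta t(s)|\asymp n^3D_i$. Moreover, $|\Delta x'|\lesssim D_{i+1}$ by (1). Conversely $D_{i+1}\lesssim|\Delta x'|+|\Delta t(s)|$, because $y_{h+n}$ and $y_{h+n-1}$ are given by $Y_0(t(s),x')$ and $Y_1(t(s),x')$.

(4) For $i\ge1$ the sequence $D_i$ is non-decreasing. Since $h_{i+6}-1\ge h_i+5$, \eqref{eq:gain} shows that $D_{i+6}\ge(1+c_0)D_i$ for a constant $c_0>0$. Finally, $D_0\lesssim D_1$ by (3).
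\end{proof}

\section{Comparison of three links}
\label{sec:three}

Let $r^0,r^1,r^2$ be hyperbolic slopes in the interior of a block of order $k$, with $\omega_{r^1},\omega_{r^2}\ne\omega_{r^0}$. For $a=1,2$, a superscript $(a)$ refers to the pair $(r^a,r^0)$. Put
\[
D_i^*=\max\bigl(D_i^{(1)},D_i^{(2)}\bigr),\qquad
R(X)=\frac{\Delta^{(2)}X}{\Delta^{(1)}X}.
\]
Thus $R(X)$ is the shape of the triangle formed by the three values of $X$.

\begin{proposition}
\label{prop:three}
Let $X$ be a local quantity at $h_k$ with $|\Delta^{(a)}X|\gtrsim D_k^{(a)}$ for $a=1,2$. Then
\[
R(\omega)/R(X)=1+O(D_k^*)\qquad\text{and}\qquad |R(\omega)|\asymp|R(X)| .
\]
\end{proposition}

\begin{proof}
We first show that the three links are nearly collinear in the local coordinates at each hinge.

\medskip
\noindent{\bf Claim.} {\it For $i\le k$ and local quantities $X,X'$ at $h_i$, we have}
\[
\bigl|\Delta^{(2)}X\,\Delta^{(1)}X'-\Delta^{(1)}X\,\Delta^{(2)}X'\bigr|\lesssim D_i^{(1)}D_i^{(2)}D_i^* .
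\]

\begin{proof}[Proof of Claim]
Put $W_j=\eps_j\bigl(v^{(2)}_{j+1}v^{(1)}_j-v^{(1)}_{j+1}v^{(2)}_j\bigr)$. Then $W_0=0$, and \eqref{eq:linear} gives
\[
W_j-W_{j-1}=\bigl(\kappa^{(2)}_j-\kappa^{(1)}_j\bigr)v^{(1)}_jv^{(2)}_j
=g_j\,\bigl(v^{(2)}_j-v^{(1)}_j\bigr)v^{(1)}_jv^{(2)}_j,
\]
where $g_j$ is the second divided difference of $g$ at the three values of $z_j$.

Let $h_l<j\le h_{l+1}$ with $l<i$, and put $d=\min(j-h_l,\,h_{l+1}-j)$. We assert that
\begin{equation}
\label{eq:infan}
|g_j|\lesssim(1+d)^{-2},\qquad |v_j^{(a)}|\lesssim D^{(a)}_{l+1}.
\end{equation}
For bounded $d$, this follows from compactness and Proposition~\ref{prop:two}. For large $d$, regard \eqref{eq:Y} as a function of $(x,x')$ on a fixed large polydisk. Its modulus is comparable to $d^2$ there, and its argument is close to $\pi$. Its logarithm therefore has bounded oscillation, and so has bounded derivatives on a smaller polydisk. This gives the second inequality. The first holds because $|g''(z)|\lesssim e^{-|\re z|}$ for $|\re z|\ge1$.

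Summing \eqref{eq:infan} over $j$ and using Proposition~\ref{prop:two}(4), we obtain
\[
|W_{h_i}|\lesssim\sum_{l\le i}D_l^{(1)}D_l^{(2)}D_l^*\lesssim D_i^{(1)}D_i^{(2)}D_i^* .
\]
By \eqref{eq:linear} and \eqref{eq:squares}, $\Delta^{(a)}X$ is a linear combination of $v^{(a)}_{h_i}$ and $v^{(a)}_{h_i+1}$. The coefficients are bounded, and those for $a=1$ and $a=2$ differ by $O(D_i^*)$. The same holds for $X'$. So the expression in the Claim is $O(|W_{h_i}|)+O(D_i^{(1)}D_i^{(2)}D_i^*)$.
\end{proof}

Call a local quantity $X$ at $h_i$ {\it good} if $|\Delta^{(a)}X|\gtrsim D_i^{(a)}$ for $a=1,2$. By the Claim, $R(X)/R(X')=1+O(D_i^*)$ for good $X,X'$. The quantities $X_0=\omega$ and $X_i=z_{h_i+5}$ $(i\ge1)$ are good. We show that
\begin{equation}
\label{eq:step}
R(X_i)/R(X_{i+1})=1+O(D_{i+1}^*)\qquad(i<k).
\end{equation}

If $n_i<n_*$, then $X_i$ is also a good local quantity at $h_{i+1}$, and \eqref{eq:step} follows. If $n=n_i\ge n_*$, then $t(s)$ is good at $h_i$ and $x'$ is good at $h_{i+1}$. Write $\Delta^{(a)}x=m^{(a)}\Delta^{(a)}t(s)$. The numbers $m^{(a)}$ are bounded, and they differ by $O(D_i^*)$ by the Claim. Equation \eqref{eq:across} becomes
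\[
\bigl(n^3-c^{(a)}m^{(a)}\bigr)\,\Delta^{(a)}t(s)=c'^{(a)}\,\Delta^{(a)}x' .
\]
By \eqref{eq:T}, the coefficients $c^{(a)}$ differ by $O(D_{i+1}^*)$, and so do the $c'^{(a)}$. Hence $R(t(s))/R(x')=1+O(D^*_{i+1})$, which proves \eqref{eq:step}.

Since $\sum_{i\le k}D_i^*\lesssim D_k^*\lesssim1$, multiplying the estimates \eqref{eq:step} gives the first assertion. In particular $|R(\omega)|\lesssim|R(X)|$. Exchanging $r^1$ and $r^2$ gives the reverse inequality.
\end{proof}

\begin{corollary}
\label{cor:scale}
For each block $J$, of order $k$, there is $\varrho(J)>0$ such that
\[
|\omega_r-\omega_{\tilde r}|\asymp\varrho(J)\,D_k
\]
for all hyperbolic slopes $r,\tilde r$ in the interior of $J$. We have $\varrho(J)=1$ if $k=0$, and $\varrho(J')\asymp n_k^{-3}\varrho(J)$ for each block $J'\subset J$ of order $k+1$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:two}(3), $D_k=0$ if and only if $\omega_r=\omega_{\tilde r}$. Every block contains pairs with $\omega_r\ne\omega_{\tilde r}$, by the last assertion of Lemma~\ref{lem:fan}. By Proposition~\ref{prop:three} with $X=X_k$, the ratios $D_0/D_k$ are comparable for two such pairs having a slope in common. Any two such pairs are linked through a third, so all these ratios are comparable. The last assertion follows from Proposition~\ref{prop:two}(3).
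\end{proof}

\section{Proof of Theorem~\ref{thm:holder}}
\label{sec:holder}

\begin{lemma}
\label{lem:diameter}
There is $\beta\in(0,1)$ with the following property. If $J'$ is a Farey interval contained in a block $J$, and $r,\tilde r$ are hyperbolic slopes in the interior of $J'$, then
\[
|\omega_r-\omega_{\tilde r}|\lesssim\varrho(J)\bigl(|J'|/|J|\bigr)^{\beta}.
\]
\end{lemma}

\begin{proof}
Let $J$ have order $k$, and let $J'=I_m$. Let $k'\ge k$ be the largest index with $h_{k'}\le m-N_0$, and put $l=m-N_0-h_{k'}$. In both chains, the fan starting at $h_{k'}$ has length greater than $l$. So $D_{k'}\lesssim(1+l)^{-2}$, by Proposition~\ref{prop:two}(1),(2) and Lemma~\ref{lem:fan}. Parts (3) and (4) of that proposition give
\[
D_k\le D_{k'}\prod_{k\le i<k'}Cn_i^{-3}\qquad\text{and}\qquad D_k\lesssim\lambda^{k'-k}D_{k'} .
\]
Take a weighted geometric mean of these, with small weight on the first. For some $\beta\in(0,1)$, we obtain
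\[
D_k\lesssim P^{-2\beta},\qquad\text{where}\quad P=(1+l)\prod_{k\le i<k'}2n_i .
\]

Let $Q_j$ be the larger denominator of the endpoints of $I_j$. Then $Q_{j+1}\le2Q_j$, and $Q_{h_i+j}\le(j+1)Q_{h_i}$ for $j\le n_i$. So $Q_m\lesssim PQ_{h_k}$. Both denominators of the endpoints of $J$ are comparable to $Q_{h_k}$. Hence $|J'|/|J|\gtrsim P^{-2}$, and the lemma follows from Corollary~\ref{cor:scale}.
\end{proof}

\begin{lemma}
\label{lem:limit}
Let $u\in[0,1]$ be rational. If hyperbolic slopes $r_n\ne u$ tend to $u$, then $\omega_{r_n}\to f(u)$. Consequently, for every Farey interval $J\subset[0,1]$, each point of $f(J)$ is a limit of points $\omega_r$ with $r$ in the interior of $J$.
\end{lemma}

\begin{proof}
We may assume that $\omega_{r_n}$ converges to some $\omega$. Then $\omega\ne0$, $\im\omega\ge0$, and $G_\omega$ is discrete by \cite{JK}. In the chain of $r_n$, the slope $u$ is the pivot of a fan whose length tends to infinity. By Lemma~\ref{lem:fan}, the values $t(u)$ tend to $4$ and eventually differ from $4$. In particular, the $\omega_{r_n}$ take infinitely many values.

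By \cite{JK}, a relation in $G_\omega$ would hold for all these values with $n$ large. It would then hold identically in the parameter, which is impossible because $G_4$ is free. Thus $\rho_\omega$ is discrete and faithful, and $\rho_\omega(\alpha_u)$ is parabolic. By Theorem~\ref{thm:riley}, $\omega=f(u)$. The last assertion follows from the continuity of $f$.
\end{proof}

For a block $J$, let $\gamma_J\in\mathrm{PSL}(2,\ZZ)$ map $[0,1]$ onto $J$. It takes Farey intervals to Farey intervals. Since the denominators of the endpoints of $J$ are comparable, $\gamma_J'\asymp|J|$ on $[0,1]$. For any interval $I$, put $\delta(I)=\diam f(I)$.

\begin{proposition}
\label{prop:blocks}
Put $\alpha=\beta/2$. For every block $J$, the following hold.
\begin{enumerate}
\item[\rm(1)] $\delta(I)\lesssim\varrho(J)(|I|/|J|)^\alpha$ for every interval $I\subset J$.
\item[\rm(2)] The set $f(J)$ contains the vertices of a triangle of area $\gtrsim\varrho(J)^2$. In particular, $\delta(J)\asymp\varrho(J)$.
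\item[\rm(3)] For each $\eta>0$ there is $c(\eta)>0$, independent of $J$, such that $\delta(I)\ge c(\eta)\varrho(J)$ for every interval $I\subset J$ with $|I|\ge\eta|J|$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) For Farey intervals, the estimate holds with exponent $\beta$ by Lemmas~\ref{lem:diameter} and \ref{lem:limit}. Using $\gamma_J$, it is therefore enough to cover any closed interval $I\subset[0,1]$ by at most two adjacent Farey intervals of length at most $\sqrt{2|I|}$.

Split $I$ at a rational $u\in I$ of least denominator. Each non-degenerate part lies in a Farey interval with endpoint $u$. Take the smallest such interval $L$. Then the part contains the next Farey interval with endpoint $u$, whose length is at least $|L|^2/2$. So $|L|\le\sqrt{2|I|}$.

(2) Let $s$ be the mediant of $J$, and let $u_0,u_1,\dots$ be its successive Farey neighbors on the right, starting from the right endpoint of $J$. Fix a large $n$, and let $u$ be the mediant of $[u_{n+1},u_n]$. Take hyperbolic slopes $r^0,r^1,r^2$ in the interior of this interval which are very close to, but different from, $u_n,u_{n+1},u$ respectively. Their chains contain a common fan of length $n$ with pivot $s$. It starts at a hinge $h_k$ whose block $J'$ satisfies $\varrho(J')\asymp\varrho(J)$.

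We apply Lemma~\ref{lem:fan}. In what follows, $o(1)$ refers to $n\to\infty$ and is uniform in $J$. We have
\begin{gather*}
\phi(u_n)=2i\sigma'+o(1),\qquad \phi(u_{n+1})=2i(\sigma'-1)+o(1),\\
\phi(u)=\phi(u_n)\phi(u_{n+1})-\phi(s)=-4\sigma'(\sigma'-1)-2+o(1).
\end{gather*}
For $r^0$, $r^1$ and $r^2$, the first, second and third of these numbers respectively is arbitrarily close to $\pm2$. Also $|\phi(u_n)\phi(u_{n+1})|\ge1$. So the three values of $\sigma'$ are
\[
\pm i+o(1),\qquad 1\pm i+o(1),\qquad \tfrac12\pm\tfrac{\sqrt3}2i+o(1).
\]
For no choice of signs are the three limits collinear.

The three values of $t(s)$ differ by $O(n^{-3})$. So $D_k^*=o(1)$ by Proposition~\ref{prop:two}(2), and the three values of $\sigma$ differ by $o(1)$. Since $t(s)=4\cos^2(\pi/(n+\sigma+\sigma'))$, it follows that
\[
\Delta^{(a)}t(s)=8\pi^2n^{-3}\bigl(\Delta^{(a)}\sigma'+o(1)\bigr).
\]
By Proposition~\ref{prop:three}, $R(\omega)=R(\sigma')+o(1)$. By Corollary~\ref{cor:scale}, $|\Delta^{(1)}\omega|\asymp n^{-3}\varrho(J)$. Fix $n$ large enough, independently of $J$, and let $r^0,r^1,r^2$ tend to $u_n,u_{n+1},u$. By Lemma~\ref{lem:limit}, the points $f(u_n),f(u_{n+1}),f(u)$ are as required.

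(3) The interval $\gamma_J^{-1}(I)$ contains one of finitely many blocks $J''$ of positive order, the finite set depending only on $\eta$. Then $\gamma_J(J'')$ is a block. By Corollary~\ref{cor:scale}, the ratio $\varrho(\gamma_J(J''))/\varrho(J)$ is bounded below in terms of $J''$. Now apply (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
The finitely many blocks of order $0$ cover $[0,1]$. So the first inequality follows from Proposition~\ref{prop:blocks}(1) and the symmetries of $f$. The last interval in the chain of $r=q/p$ has length at most $1/(p-1)$. Applying Lemmas~\ref{lem:diameter} and \ref{lem:limit} to it gives the second inequality, except for the finitely many $r$ with $N<N_0$. These are absorbed by enlarging $C$.
\end{proof}

\section{Proof of Theorem~\ref{thm:dimension}}
\label{sec:dimension}

\begin{proof}[Proof of the upper bound]
The map $\zeta\mapsto1/\Psi(1/\zeta)$ sends the unit disk conformally onto a bounded Jordan domain. By Theorem~\ref{thm:holder}, it is H\"older continuous on the unit circle. By the classical theorem of Hardy and Littlewood, it is then H\"older continuous on the closed disk. Jones and Makarov \cite{JM} proved that the image of the unit circle under a H\"older continuous conformal map of the disk has Hausdorff dimension less than $2$.
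\end{proof}

For the lower bound, rescale the arc corresponding to a block $J$ by putting
\[
f_J=\frac{f\circ\gamma_J-f(\gamma_J(0))}{\delta(J)}:[0,1]\to\CC .
\]
By Proposition~\ref{prop:blocks} and the Arzel\`a--Ascoli theorem, the closure $\mathcal F$ of this family in the uniform topology is compact. We write $\mathcal H^1$ for the one-dimensional Hausdorff measure.

\begin{lemma}
\label{lem:length}
For every $\varphi\in\mathcal F$, the continuum $\Gamma=\varphi([0,1])$ satisfies $\mathcal H^1(\Gamma)=\infty$.
\end{lemma}

\begin{proof}
Let $L$ be a block of positive order. Then $\gamma_J(L)$ is a block for each block $J$. Passing to the limit in Proposition~\ref{prop:blocks}(2),(3), we see that $\diam\varphi(L)>0$, and that $\varphi(L)$ contains the vertices of a triangle of area $\gtrsim(\diam\varphi(L))^2$.

An irrational number $\nu\in[0,1]$ lies in arbitrarily short blocks. So there is $c>0$ with the following property. For every line $\ell$ through $\varphi(\nu)$, there are arbitrarily small $d>0$ and points $\xi\in\Gamma$ with $|\xi-\varphi(\nu)|\le d$ whose distance from $\ell$ is at least $cd$. Since $\Gamma$ is connected, its part within distance $cd/2$ of $\xi$ has $\mathcal H^1$-measure at least $cd/2$. Hence $\Gamma$ has no approximate tangent line at $\varphi(\nu)$.

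This applies to all but countably many points of $\Gamma$, and $\mathcal H^1(\Gamma)>0$. But a continuum of finite $\mathcal H^1$-measure has an approximate tangent line at $\mathcal H^1$-almost every point \cite[Chapter~3]{Falconer}.
\end{proof}

\begin{lemma}
\label{lem:children}
There is $\eta\in(0,1/2)$ such that every block $J$ contains finitely many blocks $J_1,\dots,J_m$ satisfying
\[
\eta\,\delta(J)\le\delta(J_i)\le\tfrac12\delta(J),\qquad
\sum_i\delta(J_i)\ge2\,\delta(J),
\]
and such that the sets $f(J_i)$ are at mutual distance at least $\eta\,\delta(J)$.
\end{lemma}

\begin{proof}
Fix $\varphi\in\mathcal F$ and a small $d>0$. For each block $L$ of positive order with $\diam\varphi(L)<d$, take a closed disk of radius $\diam\varphi(L)$ containing $\varphi(L)$. These disks cover all but countably many points of $\varphi([0,1])$. By the Vitali covering lemma, there is a disjoint subfamily whose five-fold enlargements cover the same set. By Lemma~\ref{lem:length}, the sum of its radii tends to infinity as $d\to0$.

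Hence there are finitely many blocks $L_i$ of positive order such that the sets $\varphi(L_i)$ are disjoint, their diameters lie in $(0,1/2)$, and the sum of their diameters exceeds $2$. On a neighborhood of $\varphi$ in $\mathcal F$, these conditions persist, with the diameters and mutual distances bounded below. Cover $\mathcal F$ by finitely many such neighborhoods. Given $J$, choose one which contains $f_J$, and put $J_i=\gamma_J(L_i)$.
\end{proof}

\begin{proof}[Proof of the lower bound]
Up to complex conjugation, every subarc of $\partial\Ril$ contains $f(J_0)$ for some block $J_0$. Define $\eps>0$ by $\eta^\eps=1/2$. In Lemma~\ref{lem:children}, we then have
\[
\sum_i\delta(J_i)^{1+\eps}\ge\delta(J)^{1+\eps}.
\]
Applying the lemma repeatedly, we obtain a Cantor set in $f(J_0)$. Give it total mass $\delta(J_0)^{1+\eps}$, and at each step divide the mass of $f(J)$ among the $f(J_i)$ in proportion to $\delta(J_i)^{1+\eps}$. By induction, each $f(J)$ in the construction has mass at most $\delta(J)^{1+\eps}$. In particular, there are no atoms.

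Suppose that a set $U$ meets the Cantor set in more than one point. Take the smallest $f(J)$ in the construction which contains the intersection. Then $U$ meets two of the $f(J_i)$, so $\diam U\ge\eta\,\delta(J)$. Thus the mass of $U$ is at most $(\eta^{-1}\diam U)^{1+\eps}$. By the mass distribution principle, $\dim_Hf(J_0)\ge1+\eps$.
\end{proof}

\section{Proof of Theorem~\ref{thm:john}}
\label{sec:john}

We use Pommerenke's criterion \cite[Theorem~5.2]{Pommerenke}. A bounded Jordan domain with Riemann map $\Phi$ is a John domain if and only if there is $\tau>0$ such that $\diam\Phi(I')\le\frac12\diam\Phi(I)$ for all arcs $I'\subset I$ of the unit circle with $|I'|\le\tau|I|$. The inversion $\omega\mapsto1/\omega$ is bi-Lipschitz on $\partial\Ril$. So it is enough to prove that
\begin{equation}
\label{eq:john}
\delta(I')\lesssim\bigl(|I'|/|I|\bigr)^\alpha\,\delta(I)
\end{equation}
for closed intervals $I'\subset I\subset\RR$ with $|I|\le1$.

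Let $u$ be a rational number with denominator $p$. Its finite Farey neighbors are the points $u+1/(p^2w)$, where $w$ runs over the non-zero elements of a coset of $\ZZ$. For such $w$ with $|w|\ge1$, let $J_w$ be the Farey interval between the neighbors corresponding to $w$ and to $w+\operatorname{sgn}w$. Thus $|J_w|\asymp(pw)^{-2}$.

\begin{lemma}
\label{lem:cusp}
For each rational $u$ there is $\mu(u)>0$ with the following properties.
\begin{enumerate}
\item[\rm(1)] Assertions {\rm(1)} and {\rm(3)} of Proposition~{\rm\ref{prop:blocks}} hold for $J_w$, with $\mu(u)|w|^{-3}$ in place of $\varrho(J)$.
\item[\rm(2)] For $1\le w<w'\le\infty$, the union $U$ of the $J_{w''}$ with $w\le w''<w'$ satisfies $\delta(U)\gtrsim\mu(u)(w^{-2}-w'^{-2})$. The same holds on the other side of $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the symmetries of $f$, we may work in $[0,1]$. For a Farey interval $I_m$ with $m\ge N_0$, let $h_k$ be the last of the $h_i$ with $h_i\le m-N_0$, and put
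\[
\mu(I_m)=\varrho(I_{h_k+N_0})\,(m-h_k)^{-3}.
\]
For $m<N_0$, put $\mu(I_m)=1$. By Corollary~\ref{cor:scale}, $\mu(I_{m+1})\asymp\mu(I_m)$ along every chain, and $\mu\asymp\varrho$ on blocks. Let $\mu(u)$ be the value of $\mu$ on the Farey interval with mediant $u$, or $1$ if $u$ is an integer.

(1) The chain of $J_w$ passes through a fan of length $|w|+O(1)$ with pivot $u$, and $J_w$ has the form $I_{h+1}$, where $h$ is a hinge or $0$. So $\mu(J_w)\asymp\mu(u)|w|^{-3}$. Moreover, $J_w$ is the union of $2^{N_0-1}$ blocks, which have comparable lengths and satisfy $\varrho\asymp\mu(J_w)$. Now apply Proposition~\ref{prop:blocks}.

(2) If $w$ or $w'-w$ is bounded, this follows from (1). Otherwise, approximate the endpoints of $U$ by hyperbolic slopes; by continuity we may assume that $w'$ is finite. Their chains contain fans with pivot $u$ of lengths $w+O(1)$ and $w'+O(1)$. By Lemma~\ref{lem:fan},
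\[
|\Delta t(u)|=4\pi^2(w^{-2}-w'^{-2})+O(w^{-3})\asymp w^{-2}-w'^{-2}.
\]
The assertion now follows from Proposition~\ref{prop:two}(2), Corollary~\ref{cor:scale} and Lemma~\ref{lem:limit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:john}]
We first find a rational $u$ such that $I-\{u\}$ is covered by the corresponding intervals $J_w$, and such that each $J_w$ meeting the interior of $I$ has length $\lesssim|I|$.

If an integer lies in the interior of $I$, take it to be $u$. Otherwise, let $L$ be the smallest Farey interval containing $I$. Its mediant lies in the interior of $I$; let $p_0$ be the denominator of the mediant. If $|I|\le1/(2p_0^2)$, take $u$ to be the mediant. If not, take $u$ to be an endpoint of $L$ with least denominator. In this case $L-\{u\}$ is a union of intervals $J_w$ of length at most $4/p_0^2<8|I|$.

Let $p$ be the denominator of $u$. Let $M$ be the least $|w|$ such that $J_w$ meets the interior of $I$, and put
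\[
\Lambda=p^2M^2|I|\gtrsim1 .
\]
We assert that
\begin{equation}
\label{eq:lower}
\delta(I)\gtrsim\mu(u)M^{-3}\Lambda .
\end{equation}
The interval $I$ contains a definite proportion of some $J_w$ with $|w|\le M+1$. So for bounded $\Lambda$, \eqref{eq:lower} follows from Lemma~\ref{lem:cusp}(1). For large $\Lambda$, the interval $I$ contains a union of consecutive $J_w$ which starts at $|w|=M+1$ and has length $\gtrsim|I|$. Since $w^{-2}-w'^{-2}\ge w^{-1}(w^{-1}-w'^{-1})$, Lemma~\ref{lem:cusp}(2) gives $\delta(I)\gtrsim\mu(u)p^2|I|/M$. This is \eqref{eq:lower}.

Now put $\tau=|I'|/|I|$. By Lemma~\ref{lem:cusp}(1), the total contribution to $\delta(I')$ of the $J_w$ contained in $I'$ is at most a constant multiple of
\[
\mu(u)\sum_{J_w\subset I'}|w|^{-3}\lesssim\mu(u)p^2|I'|/M=\mu(u)M^{-3}\tau\Lambda .
\]
At most two other intervals $J_w$ meet the interior of $I'$. Each contributes at most a constant multiple of
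\[
\mu(u)|w|^{-3}\bigl(p^2w^2|I'|\bigr)^\alpha\le\mu(u)M^{-3}(\tau\Lambda)^\alpha .
\]
Since $\Lambda\gtrsim1$, comparison with \eqref{eq:lower} gives \eqref{eq:john}.
\end{proof}

\end{document}
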